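\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Mean}{Mean}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Backward orbits of subvarieties]{Backward orbits of subvarieties under
polarized endomorphisms and the dynamical Mordell--Lang conjecture}
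\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under two conditions on the ramification, we prove that the iterated preimages
of a subvariety by a primitive polarized endomorphism become varieties of general
type, unless they lie in proper periodic subvarieties. Consequently the
Bombieri--Lang conjecture implies the dynamical Mordell--Lang conjecture for the
Zariski dense orbits of such endomorphisms over number fields. This applies to a
general endomorphism of projective space, in every dimension and degree.
\end{abstract}
\subjclass[2020]{37P55, 14E20, 14G05}
\keywords{polarized endomorphism, variety of general type, dynamical Mordell--Lang conjecture}
\maketitle

\section{Introduction}

The base field is $\CC$ unless a number field is specified. An endomorphism $f$
of a projective variety $X$ is \emph{polarized} if $f^*H\sim qH$ for an ample
divisor $H$ and an integer $q>1$. Nakayama and Zhang \cite{NZ} described such
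varieties $X$ by means of equivariant coverings and fibrations, and their
description was developed in \cite{GKP} and \cite{MZ}. Much less is known about
the subvarieties of $X$ and the way in which orbits meet them. The main problem
here is the \emph{dynamical Mordell--Lang conjecture} \cite{GT}. In one of its
equivalent forms, it says that a Zariski dense orbit has only finitely many
points in each proper closed subset.

The conjecture is known for \'etale maps \cite{BGT}, for polynomial maps of the
affine plane \cite{Xi1}, and for endomorphisms of $\PP^n$ with algebraically
independent coefficients \cite{Fa}; see \cite{Xi2} for a survey. The $p$-adic
method of \cite{BGT} needs a prime modulo which the orbit eventually avoids the
ramification divisor, and such primes are expected to be scarce in high dimension
\cite{BG+}. In this article we use the ramification instead of avoiding it.

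Let $f$ be a polarized endomorphism of a normal projective variety $X$ of
dimension $n\geq2$. A subvariety $Z\ne X$ is \emph{totally invariant} if
$f^{-a}(Z)=Z$ for some $a\geq1$. We consider three conditions.
\begin{itemize}
\item[(P1)] $f$ is \emph{primitive}: no iterate of $f$ lifts to a finite covering
of $X$ on which it preserves a non-trivial rational fibration. Precisely, if
$\FF$ is a finite extension of $\CC(X)$ and $\phi\colon\FF\to\FF$ extends some
$(f^a)^*$, then every subfield $\CC\subset\EE\subset\FF$ with
$\phi(\EE)\subset\EE$ has transcendence degree $0$ or $n$.
\item[(P2)] No subvariety of codimension at least two is totally invariant.
\item[(P3)] Some component of the ramification divisor is not preperiodic, or is
periodic but not totally invariant.
\end{itemize}
Condition (P3) holds whenever $f$ is not postcritically finite. A \emph{backward
chain} is a sequence $(V_k)_{k\geq0}$ of subvarieties with $f(V_{k+1})=V_k$.
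Our main results are Theorems~\ref{ThA} and \ref{ThB}.

\begin{theorem}\label{ThA}
Assume \textup{(P1)--(P3)}. Let $(V_k)$ be a backward chain with $0<\dim V_0<n$.
If $V_0$ is not contained in a proper periodic subvariety, then $V_k$ is of
general type for all large $k$.
\end{theorem}

Nothing is assumed on the singularities of $X$ or $V_0$, on the irreducibility
of $f^{-k}(V_0)$, or on the position of $V_0$ relative to the branch divisors.

For a number field $K\subset\CC$, the \emph{Bombieri--Lang conjecture} over $K$
asserts that the $K$-rational points of a positive-dimensional variety of general
type are not Zariski dense. Two proofs of it have recently been announced, one by
Alp\"oge and a collaborator and one by OpenAI; see the introduction of \cite{EC}.
We have not examined these proofs, and we keep the statement as a hypothesis.

\begin{theorem}\label{ThB}
Assume \textup{(P1)--(P3)}, with $X$ and $f$ defined over a number field $K$.
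Assume the Bombieri--Lang conjecture over $K$ in dimensions less than $n$. Let
$Z$ be a proper closed subset of $X$. Then\emph{:}
\begin{enumerate}
\item For large $k$, the set $Z\cap f^k(X(K))$ is contained in a finite union of
proper periodic subvarieties.
\item If $x\in X(K)$ has a Zariski dense orbit, then $f^k(x)\in Z$ for only
finitely many $k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{CorC}
For all $n\geq2$ and $q\geq2$, Theorems~\textup{\ref{ThA}} and
\textup{\ref{ThB}} apply to every member of a Zariski dense open subset of the
space of endomorphisms of $\PP^n$ given by forms of degree $q$.
\end{corollary}

Theorem~\ref{ThA} needs hypotheses of this kind. The fibers of an invariant
fibration form backward chains, and they are never of general type. So do the
elliptic curves in an abelian surface, for an isogeny $f$. We do not know how far
(P2) and (P3) can be relaxed, and we do not prove the dynamical Mordell--Lang
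conjecture for the polarized endomorphisms that violate one of the conditions.

Theorem~\ref{ThA} is a dynamical counterpart of Ueno's theorem on subvarieties of
abelian varieties \cite{Ue}. The closest earlier result known to us is
Pakovich's theorem \cite{Pa} on the genus of the curves $A^{\circ k}(x)=U(y)$
for rational functions $A$ and $U$, which he combined with Faltings' theorem to
study orbits. Rational points on towers of preimages are also considered in
\cite{MMSZ} and \cite{BMS}.

The proof runs as follows. If no $V_k$ is of general type, then the tower carries
a movable class of curves on which all the canonical divisors are non-positive.
We use this class to define heights on the function fields $\CC(V_k)$. A volume
estimate shows that the tower is almost unramified on \emph{all} its sheets
(Proposition~\ref{prop:unram}). Hence the tangent spaces of the $V_k$ have bounded
height, and this makes $V_k$ almost transversal to each divisor that is not
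postcritical (Proposition~\ref{prop:trans}). Two different sheets must then meet
the ramification of $f$ at the same places. From this we obtain infinitely many
correspondences of $X$ that are covered by rational curves of bounded degree
(Proposition~\ref{prop:corr}), which contradicts (P1) or (P3).

\subsection*{Notation and Conventions}
Varieties and subvarieties are irreducible. We take $H$ very ample, defining a
projectively normal embedding $X\subset\PP^N$, and degrees are measured by $H$.
For a finite surjective morphism $\varphi$ of normal varieties, $e_D(\varphi)$
denotes the ramification index along a prime divisor $D$; the same notation is
used if $\varphi$ is generically finite and does not contract $D$. A prime
divisor $D$ of $X$ is \emph{critical} if $e_D(f)>1$, and the divisors $f^i(D)$
with $D$ critical and $i\geq1$ are \emph{postcritical}. We write $\SP$ for the
finite set of preperiodic postcritical divisors. If $f^a(P)=P$ for a prime divisor
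$P$, then $\deg(f^a)^*P=q^a\deg P$. So $e_P(f^a)\leq q^a$, with equality if and
only if $f^{-a}(P)=P$. In particular, totally invariant divisors belong to $\SP$.
The ideal sheaf of a closed subset $Z$ is $I_Z$.

The \emph{density} of a set of natural numbers is its upper Banach density. We
fix a non-principal ultrafilter and write $\Mean_k a_k$ for the limit along it
of the Ces\`aro averages of a bounded sequence. This mean is shift invariant, and
sets of density zero have mean zero. \emph{Almost all} means outside a set of mean
zero; a sequence need only be defined and bounded for almost all $k$ to have a
mean. If $I$ has positive density (resp.\ mean), then so has $I\cap(I+a)$ for
infinitely many $a$.

\section{Some basic properties}

We begin with a standard recurrence argument (cf.\ \cite{Gi}, \cite{BGT2}).

\begin{lemma}\label{lem:rec}
\begin{enumerate}
\item Let $Z_k$ be subvarieties of a projective scheme, indexed by a set of
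positive density. There is a subvariety $Z$ such that $I=\{k: Z_k\subset Z\}$ has
positive density, while $\{k:Z_k\subset Z'\}$ has density zero for each closed
$Z'\subsetneq Z$.
\item Let $(V_k)$ be a backward chain such that $V_0$ lies in no proper periodic
subvariety. Then $\{k:V_k\subset Z'\}$ has density zero for each closed
$Z'\subsetneq X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a minimal closed subset $Z$ for which $I$ has positive density. If
(2) fails, then (1) gives such a $Z\ne X$ for the $V_k$. Choose $a\geq1$ with
$I\cap(I+a)$ of positive density. For $k$ in this set,
$V_k\subset Z\cap f^{-a}(Z)$. Hence $f^a(Z)=Z$, and $V_0$ lies in the periodic
subvariety $f^k(Z)$.
\end{proof}

In the next two lemmas $X$ need not be normal. An \emph{invariant covering family}
is a family $(F_b)$ of subvarieties with Zariski dense union, parametrized by a
variety $B$, such that $f(F_b)=F_{g(b)}$ for general $b$ and a dominant rational
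self-map $g$ of $B$. The descent of the polarization in the following proof is
the one used in \cite{Na} and \cite[Lemma~4.1]{NZ}.

\begin{lemma}\label{lem:family}
Let $(F_b)$ be an invariant covering family of $e$-dimensional subvarieties. Let
$Y$ be the normalization of its closure in the Chow variety, and $U$ the
normalization of the universal family over $Y$. Then $f$ induces finite
surjective endomorphisms of $Y$ and $U$, and $U\to X$ is generically finite. In
particular, $f$ is not primitive if $0<e<\dim X$.
\end{lemma}

\begin{proof}
General members have the same degree, so $f_*F_b=q^eF_{g(b)}$. On Chow varieties,
$f_*$ is finite and multiplication by $q^e$ is injective. Hence $q^{-e}f_*$
defines a finite endomorphism $g$ of $Y$, and $f\times g$ induces one of $U$. The
Chow polarization $M$ has degree $H^{e+1}\cdot U_C$ on a curve $C\subset Y$, where
$U_C$ is the total space of the family of cycles over $C$. The projection formula
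gives $g^*M\equiv qM$, so $\deg g=q^{\dim Y}$. Thus a general member is the image
of $q^{\dim Y}$ members, each of which maps onto it with degree $q^e$. Counting
the preimages of a general point of $X$, we get $\dim Y+e\leq\dim X$.
\end{proof}

\begin{lemma}\label{lem:curves}
Let $(V_k)$ be a backward chain, $Y_k\to V_k$ resolutions, and $\varepsilon>0$.
Suppose that $K_{Y_k}+\varepsilon H$ is not pseudo-effective for all $k$ in a set
of positive density. Then there are $a,e\geq1$ and an irreducible closed family
$\SY$ of $e$-cycles on $X$ such that\emph{:}
\begin{enumerate}
\item a general member of $\SY$ is a subvariety, and $f^a_*\SY=q^{ae}\SY$\emph{;}
\item for $k$ in a set of positive density, $V_k$ is covered by members of $\SY$
contained in $V_k$, and these members are Zariski dense in $\SY$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{BDPP} and \cite{MM}, these $V_k$ are covered by rational curves of degree
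at most $2\dim X/\varepsilon$. Given a subvariety $V$ and a number $\delta$,
consider the rational functions on $V$ that are constant on the general member of
every covering family of rational curves of degree at most $\delta$. They form an
algebraically closed subfield of $\CC(V)$, in the relative sense. Call the closure
of a general fiber of the corresponding rational map a \emph{$\delta$-fiber}, and
let $e(V,\delta)$ be its dimension. On a resolution, two general points of a
$\delta$-fiber are joined by a chain of at most $\dim V$ free rational curves of
degree at most $\delta$, and the chain can be smoothed within the fiber. Hence a
$\delta$-fiber has degree at most $(\delta\dim V)^{e(V,\delta)}$; see
\cite[IV.4, II.7 and V.2]{Ko}. Moreover $f^a$ maps $\delta$-fibers of $V_k$ into
$q^a\delta$-fibers of $V_{k-a}$.

Let $e\geq1$ be the largest integer such that $\{k:e(V_k,\delta)=e\}$ has positive
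density for some $\delta$, and fix such a $\delta$. For $k$ in this set, let $\SY_k$
be the closure of the family of $\delta$-fibers of $V_k$. The $\SY_k$ lie in a
fixed projective scheme. Apply Lemma~\ref{lem:rec}(1) to get $\SY$ and $I$, and
choose $a$ with $I\cap(I+a)$ of positive density. For $k$ in this set, apart from
a set of density zero, $e(V_{k-a},q^a\delta)=e$. So $f^a$ maps $\delta$-fibers of
$V_k$ onto $\delta$-fibers of $V_{k-a}$. These have the same degree, being members
of $\SY$. Thus $f^a_*\SY_k\subset q^{ae}\SY$. By the minimality of $\SY$, the same
holds for $\SY$, and equality follows since $f^a_*$ is finite.
\end{proof}

From now on $X$ is normal of dimension $n\geq2$.

\begin{lemma}\label{lem:big}
Assume \textup{(P1)}, and let $R$ be a critical divisor that is not totally
invariant. Then $m\sum_{i=0}^m(f^i)^*R-H$ is linearly equivalent to an effective
divisor for some $m\geq1$.
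\end{lemma}

\begin{proof}
The function field of the Albanese image of a smooth model of $X$ is stable under
$f^*$. If it had transcendence degree $n$, then $X$ would not be uniruled, and
$f$ would be \'etale in codimension one by \cite[Theorem~3.2]{NZ}. So the
Albanese variety is trivial, and the divisor class group of $X$ is finitely
generated. The divisors $(f^i)^*R$ have infinitely many components in all. Hence
some non-constant rational function has all its zeros and poles among them. The
field generated by such functions is stable under $f^*$, so it has transcendence
degree $n$. Therefore a finite sum of the $(f^i)^*R$ is big.
\end{proof}

The next lemma is an algebraic version of the decay of Lelong numbers under
pullback (cf.\ \cite{FJ}, \cite{DS}).

\begin{lemma}\label{lem:val}
Assume \textup{(P2)}. Let $\fa\neq0$ be an ideal sheaf whose zero set contains no
totally invariant divisor. Then $\Mean_j q^{-j}v((f^j)^*\fa)=0$ for every
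divisorial valuation $v$ of $\CC(X)$.
\end{lemma}

\begin{proof}
Put $v_j=q^{-j}v\circ(f^j)^*$. A non-zero section of $mH$ has order $O(m)$ at $v$,
so $v_j(\fb)$ is bounded for each ideal $\fb\neq0$. Call a proper subvariety $Z$
\emph{charged} if $\Mean_jv_j(I_Z)>0$. If the lemma fails, a component of the zero
set of $\fa$ is charged. By the hypotheses, it suffices to show that a charged
subvariety $Z$ of least dimension is totally invariant. Let $c$ be its codimension.

Choose $\delta>0$ such that $A=\{j:v_j(I_Z)\geq\delta\}$ has positive mean. If $\fb$
does not vanish along $Z$, then $v_j(\fb+I_Z)=\min\{v_j(\fb),v_j(I_Z)\}$ has mean
zero, so $v_j(\fb)$ has mean zero on $A$. Let $a$ be one of the infinitely many
integers for which $A\cap(A-a)$ has positive mean. Let $w$ be the limit of $v_j$
along an ultrafilter containing this set and all sets of mean one. Then $w$ is a
real valuation with center $Z$, and
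\[ w((f^a)^*I_Z)\geq\delta q^a. \]
In particular $f^a(Z)=Z$.

Fix a finite linear projection $\pi\colon X\to\PP^n$ and a smooth model $X'$ on
which $v$ is a divisor. The ramification divisor of
$\pi\circ f^j\colon X'\to\PP^n$ belongs to $|K_{X'}+(n+1)q^jH|$. So the log
discrepancy of $v_j$ over $\PP^n$ is at most a constant $C$. Let
$(S,\mathfrak n)$ be the local ring of $\PP^n$ at $\pi(Z)$. If $D$ is a
hypersurface and $t\ord_{\mathfrak n}D<1$, then the multiplier ideal
$\mathcal J(tD)$ is trivial in $S$ \cite[Proposition~9.5.13]{La}. Passing to the
limit in $v_j(\mathcal J(tD))\geq tv_j(D)-C$, we obtain $tw(D)\leq C$. Thus
$w\leq C\ord_{\mathfrak n}$ on $S$.

Put $\mathfrak q=(f^a)^*I_Z\cdot\SO_{X,Z}$. We have shown that
$\mathfrak q^m\cap S\subset\mathfrak n^{\lceil m\delta q^a/C\rceil}$ for all $m$.
So the Samuel multiplicity satisfies $e(\mathfrak q)\geq c_1q^{ac}$, with $c_1>0$
independent of $a$. On the other hand,
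$q^{a(n-c)}e(\mathfrak q)=d_a\,e(\SO_{X,Z})$, where $d_a$ is the degree of $f^a$
on the completion of $\SO_{X,Z}$. This completion is a domain, and $d_a$ is
multiplicative in $a$. If $a_0$ is the period of $Z$, it follows that
$d_{a_0}=q^{a_0n}=\deg f^{a_0}$. Hence $f^{-a_0}(Z)=Z$.
\end{proof}

\begin{dfn}
A \emph{movable functional} on a projective variety $\Lambda$ is a linear form
$\ell$ on the Cartier divisors of all its projective birational models which is
compatible with pullback, zero on principal divisors, and non-negative on
effective divisors. For an ideal sheaf $\fa\ne0$, we write $\ell(\fa)$ for its
value on the effective divisor defined by $\fa$ on the blow-up of $\fa$.
\end{dfn}

The following estimate is in the spirit of the bounds for greatest common divisors
in \cite{BCZ} and \cite{Ya}.

\begin{lemma}\label{lem:orth}
Let $\ell$ be a movable functional on $\Lambda$, let $A$ be very ample, and let
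$\fa_j$ $(j\geq0)$ be non-zero ideal sheaves such that\emph{:}
\begin{enumerate}
\item $\fa_j\otimes\SO(q^jA)$ is generated by global sections\emph{;}
\item only finitely many prime divisors of $\Lambda$ lie in the zero set of some $\fa_j$\emph{;}
\item $\Mean_jq^{-j}v(\fa_j)=0$ for every divisorial valuation $v$.
\end{enumerate}
Then $\inf_jq^{-j}\ell(\fa_j)=0$.
\end{lemma}

\begin{proof}
Let $r=\dim\Lambda$, and let $\alpha_j$ be $q^{-j}$ times the divisor defined by
$\fa_j$. Then $M_j=A-\alpha_j$ is semi-ample. Let $\Gamma$ be a product of $r-1$
semi-ample classes on a fixed smooth model $\Lambda'$. A multiple of $\Gamma$ is
represented by a curve avoiding any given subset of codimension two. So
$\alpha_j\cdot\Gamma=q^{-j}\sum_F\ord_F(\fa_j)\,F\cdot\Gamma$, where $F$ runs over
the prime divisors of $\Lambda'$. By (2) only a fixed finite set of $F$
contributes, and by (3) the sum has mean zero.

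Given $\eta>0$, we can therefore choose $j_1<j_2<\cdots$ successively, so that
$\alpha_{j_t}$ has degree at most $\eta$ on each product of $r-1$ classes among
$A,M_{j_1},\dots,M_{j_{t-1}}$. Then a product of $r$ of the $M_{j_t}$ with distinct
indices is at least $A^r-r\eta$, and all other products are non-negative. Let
$\alpha$ be the average of $\alpha_{j_1},\dots,\alpha_{j_T}$. For large $T$ we get
$\vol(A-\alpha)\geq A^r-2r\eta$.

Let $0<\theta<1$ be rational. For divisible $m$, multiplication by a general
section of $m(1-\theta)A$ gives an injection
\[ H^0(m\theta A)/H^0(m\theta A-m\alpha)\longrightarrow H^0(mA)/H^0(mA-m\alpha). \]
Hence $\vol(\theta A-\alpha)\geq\theta^rA^r-2r\eta$, which is positive for small
$\eta$. Then $\ell(\alpha)\leq\theta\ell(A)$. Since $\theta$ is arbitrary, the lemma
follows.
\end{proof}

\begin{corollary}\label{cor:gcd}
Assume \textup{(P2)}. Let $\ell$ be a movable functional on $X$ such that
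$\ell(f^*\fa)\geq q\ell(\fa)$ for all $\fa\ne0$. Then $\ell(\fa)=0$ whenever the
zero set of $\fa$ has codimension at least two.
\end{corollary}

\begin{proof}
Apply Lemmas~\ref{lem:val} and \ref{lem:orth} to $\fa_j=(f^j)^*\fa$.
\end{proof}

For a big divisor $D$ on a smooth projective variety $Y$ of dimension $d$, let
$\langle D^{d-1}\rangle$ be the positive intersection product. We use the following
facts from \cite{BFJ}. This class depends continuously on $D$, is non-negative on
effective divisors, and satisfies $\langle D^{d-1}\rangle\cdot D=\vol(D)$. The
derivative of $\vol$ at $D$ is $d\langle D^{d-1}\rangle$. For a prime divisor $F$,
the number $\langle D^{d-1}\rangle\cdot F$ is the restricted volume $\vol_{Y|F}(D)$.

\begin{lemma}\label{lem:vol}
Let $Y$ be a resolution of a $d$-dimensional subvariety of $\PP^N$, and suppose
that $D=K_Y+(d+1)H$ is big. Let $E$ be a reduced divisor whose components are smooth
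and not contracted in $\PP^N$. If $u>0$ and $D-uE$ is not big, then
$\langle D^{d-1}\rangle\cdot E\geq(1+u)^{-d}\vol(D)$.
\end{lemma}

\begin{proof}
Let $F$ be a component of $E$. A general projection of $F$ to $\PP^{d-1}$ shows that
$K_F+(d+1)H$ has a non-zero section. It lifts to a section of $D+F$, since
$H^1(Y,D)=0$ by Kawamata--Viehweg vanishing. So $D+E$ has a section that does not
vanish along $F$. From $(1+t)D=(D-tE)+t(D+E)$ we get
$\vol_{Y|F}(D-tE)\leq(1+t)^{d-1}\vol_{Y|F}(D)$ for rational $t\geq0$. Let
$u_0\leq u$ be the supremum of the $t$ for which $D-tE$ is big. Then
\[ \vol(D)=\int_0^{u_0}d\,\langle(D-tE)^{d-1}\rangle\cdot E\;dt
\leq(1+u)^d\,\langle D^{d-1}\rangle\cdot E. \qedhere \]
\end{proof}

\section{Chains without members of general type}

In this section we assume (P1)--(P3). We fix a backward chain $(V_k)$ of dimension
$d$, with $0<d<n$, such that $V_0$ lies in no proper periodic subvariety and
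\emph{no $V_k$ is of general type}. By Lemma~\ref{lem:rec}, a given proper closed
subset of $X$ contains $V_k$ for almost no $k$. We use this without further
mention. We may replace $f$ by $f^a$ and $(V_k)$ by $(V_{ak+b})$.

\subsection*{Tangent spaces}
Write $f$ as a tuple $\Phi$ of forms of degree $q$. Let $\GG$ be the Grassmannian of
$(d+1)$-dimensional subspaces of $\CC^{N+1}$, with tautological subbundle
$\mathcal S$. Let $G_k\subset X\times\GG$ be the closure of the set of pairs $(x,S)$,
where $x$ is a smooth point of $V_k$ and $S$ is the tangent space to the cone over
$V_k$ at $x$. The rational map $\tilde f(x,S)=(f(x),d\Phi_x(S))$ is defined at the
generic point of $G_{k+1}$ and maps it to that of $G_k$.

Apply Lemma~\ref{lem:rec}(1) to the $G_k$ to get a subvariety $\Lambda$. As in the
proof of Lemma~\ref{lem:rec}(2), some $\tilde f^a$ induces a dominant rational
self-map of $\Lambda$. Then $G_k\subset\Lambda$ implies $G_{k-a}\subset\Lambda$.
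Passing to an iterate and a subchain, we may assume that $\Lambda$ is invariant
under $\tilde f$ and contains every $G_k$. A given proper closed subset of $\Lambda$
contains $G_k$ for almost no $k$, and $\Lambda$ dominates $X$.

\subsection*{A movable class}
Choose resolutions $Y_k\to V_k$ with morphisms $Y_{k+1}\to Y_k$ lifting $f$. Let
$H_k$ be the pullback of $H$ to $Y_k$; we omit pullbacks from the notation, so that
$H_0\sim q^kH_k$. Let $\Delta_k$ be the sum of the prime divisors of $Y_k$ that are
contracted in $X$ or are mapped into a totally invariant divisor. We may assume
that $\Delta_k$ has simple normal crossings.

Consider the classes $\gamma\in N_1(Y_k)_{\mathbb R}$ that are non-negative on
effective divisors and satisfy $\gamma\cdot H_0=1$ and $\gamma\cdot K_{Y_k}\leq0$.
They form a compact set, which is not empty because $K_{Y_k}$ is not big.
Push-forward maps the set for $k+1$ into the set for $k$. So we can fix a sequence
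$(\gamma_k)$ of such classes that is compatible with push-forward.

\begin{lemma}\label{lem:Delta}
For each $\varepsilon>0$ and almost all $k$, the divisor $K_{Y_k}+\varepsilon H_k$ is
pseudo-effective and $\gamma_k\cdot\Delta_k\leq\varepsilon q^{-k}$.
\end{lemma}

\begin{proof}
If the first assertion fails, Lemma~\ref{lem:curves} gives an invariant covering
family, for an iterate of $f$, whose members have dimension between $1$ and $d$.
This contradicts (P1) by Lemma~\ref{lem:family}.

The Jacobian of $d+1$ general linear forms is a non-zero section of
$K_{Y_j}+(d+1)H_j$ which vanishes on all contracted divisors. So
$K_{Y_j}+CH_j-\Delta_j$ has a non-zero section, with $C$ independent of $j$.
Logarithmic forms pull back to logarithmic forms. Hence, for $j\geq k$,
\[ \gamma_k\cdot(K_{Y_k}+\Delta_k)\leq\gamma_j\cdot(K_{Y_j}+\Delta_j)
\leq\gamma_j\cdot(2K_{Y_j}+CH_j)\leq Cq^{-j}. \]
Thus $\gamma_k\cdot\Delta_k\leq-\gamma_k\cdot K_{Y_k}$, and the second assertion follows
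from the first.
\end{proof}

\subsection*{Heights}
Put $\KK_k=\CC(V_k)$, and let $y_k\in X(\KK_k)$ be the generic point of $V_k$. Let
$\KK'$ be a finite extension of $\KK_k$, and $Y'$ the normalization of $Y_k$ in
$\KK'$. A \emph{$k$-place} of $\KK'$ is a prime divisor $F'$ of $Y'$. If it lies over
$F\subset Y_k$, we give it the weight
\[ w_k(F')=\frac{[\CC(F'):\CC(F)]}{[\KK':\KK_k]}\;\gamma_k\cdot F\;\geq0 . \]
Extend $w_k$ linearly to Weil divisors. It is compatible with pullback, zero on
principal divisors, and invariant under conjugation over $\KK_k$. Note that on
$\KK_{k+1}$ the weights $w_k$ and $w_{k+1}$ are different in general, since $w_k$
treats all sheets over $Y_k$ equally. Let $r_k(\KK')$ be the weight of the
ramification divisor of $Y'\to Y_k$. Then
\begin{equation}\label{eq:K}
w_k(K_{Y'})\leq r_k(\KK').
\end{equation}

For a $\KK'$-point $y$ of a projective variety and a Cartier divisor $B$, put
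$h_k(y,B)=w_k(y^*B)$. For an ideal sheaf $\fa$ not vanishing at $y$, put
$h_k(y,\fa)=\sum_{F'}w_k(F')\ord_{F'}(y^*\fa)$. These do not depend on $\KK'$. We have
$h_k(y_l,H)=q^{-l}$ for $l\geq k$, and $h_k(y,B)\geq0$ if $B$ is effective and does
not contain $y$.

Almost all $y_k$ lift to a given birational model of $X$. For a divisor $B$ on it,
$mH\pm B$ are linearly equivalent to effective divisors for some $m$. So
$B\mapsto\Mean_kq^kh_k(y_k,B)$ is a movable functional on $X$. The compatibility of
the $\gamma_k$ gives $h_{k+1}(y_{k+1},f^*\fa)\geq h_k(y_k,\fa)$. By
Corollary~\ref{cor:gcd},
\begin{equation}\label{eq:gcd}
\Mean_kq^kh_k(y_k,I_Z)=0\qquad\text{if }\operatorname{codim}Z\geq2.
\end{equation}

\begin{proposition}\label{prop:unram}
For every $m\geq1$, we have $\Mean_kq^kr_k(\KK_{k+m})=0$.
\end{proposition}

\begin{proof}
For a $k$-place $F'$, write $e(F')$ for its ramification index over $Y_k$.

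\emph{Step}~1. We shall prove: \emph{There is a constant $C$, and for each
$\eta>0$ there is an integer $e_0$, with the following property. For every $M$ and
almost all $k$, we have $r_k(\KK_{k+M})\leq Cq^{-k}$, and
$\sum e(F')w_k(F')\leq\eta q^{-k}$, where the sum is over the $k$-places of
$\KK_{k+M}$ that lie over $\Delta_k$ or satisfy $e(F')>e_0$.}

Let $Z$ be the union of the singular loci of $X$ and of the branch divisor of $f^M$.
By Lemma~\ref{lem:Delta} and \eqref{eq:gcd}, the places over $\Delta_k$ and those at
which $y_k$ specializes into $Z$ contribute an arbitrarily small multiple of
$q^{-k}$ to $\sum e(F')w_k(F')$, for almost all $k$. Let $F'$ be any other place with
$e(F')>1$. Over $X\setminus Z$, the map $f^M$ has the local form
$(z_1^e,z_2,\dots,z_n)$. So $y_{k+M}$ specializes at $F'$ to a smooth point of $X$ on a
prime divisor $D$ with $e(F')\leq e_D(f^M)$.

Fix a hypersurface section $Q$ of $X$ that contains the ramification divisor of $f$
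with its multiplicities. Then
$e_D(f^M)-1\leq\sum_{i=1}^M\ord_{F'}(y_{k+i}^*Q)$. Since $h_k(y_{k+i},Q)$ is a
constant times $q^{-k-i}$, this gives the first inequality.

Let $\nu$ be the number of critical divisors, and put $e_0=(\deg f)^{\nu+t}$. If
$e_D(f^M)>e_0$, then more than $t$ terms of $D,f(D),\dots,f^{M-1}(D)$ are periodic and
critical. So $P=f^{M-t}(D)$ is a periodic member of $\SP$. It is not totally
invariant, because $F'$ does not lie over $\Delta_k$. Moreover
\[ e_D(f^M)=e_P(f^t)\,e_D(f^{M-t})\leq e_P(f^t)\ord_{F'}(y_{k+t}^*I_P). \]
So these places contribute at most a constant times $q^{-k}\sum_Pq^{-t}e_P(f^t)$. The
last sum tends to zero as $t\to\infty$, and we choose $t$ accordingly.

\emph{Step}~2. Suppose that the proposition fails. Then, for some $\eta>0$, the set
$I=\{k:r_k(\KK_{k+m})\geq2\eta q^{-k}\}$ has positive mean. Take $e_0$ from
\emph{Step}~1, and fix
\[ u>(C+d+1)e_0/\eta,\qquad T>(1+u)^d, \]
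with $T$ an integer. By repeated recurrence, there are $0=a_1<\dots<a_T$ with
$a_{i+1}-a_i\geq m$ such that $\bigcap_i(I-a_i)$ has positive mean. For $k$ in this
set put $k_i=k+a_i$ and $J=k_T+m$. The differences $J-k_i$ do not depend on $k$. So
we can choose $k$ such that \emph{Step}~1 applies to each $\KK_J/\KK_{k_i}$, and such
that $K_{Y_k}+H_J$ is pseudo-effective (Lemma~\ref{lem:Delta}).

Let $E_i$ be the reduced sum of the $k_i$-places $F'$ of $\KK_J$ such that $F'$ is not
over $\Delta_{k_i}$, $e(F')\leq e_0$, and the restriction of $F'$ to $\KK_{k_i+m}$ is
ramified over $\KK_{k_i}$. By \emph{Step}~1,
\begin{equation}\label{eq:E}
w_{k_i}(E_i)\geq\eta q^{-k_i}/e_0 .
\end{equation}
The components of $E_i$ are not contracted in $X$. We regard them as divisors on a
resolution $Y\to Y_J$ on which they are all smooth. Put $D=K_Y+(d+1)H_J$.

The intervals $(k_i,k_i+m]$ are disjoint, so $\sum_iE_i$ is at most the ramification
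divisor of $Y\to Y_k$. Hence $D-\sum_iE_i$ is big, and
\[ \sum\nolimits_i\langle D^{d-1}\rangle\cdot E_i\leq\vol(D). \]
On the other hand, the push-forward of $D$ to the normalization of $Y_{k_i}$ in
$\KK_J$ has weight at most $(C+d+1)q^{-k_i}$, by \eqref{eq:K}. By \eqref{eq:E}, the
push-forward of $D-uE_i$ has negative weight, so $D-uE_i$ is not big.
Lemma~\ref{lem:vol} now gives $T(1+u)^{-d}\vol(D)\leq\vol(D)$. This contradicts the
choice of $T$.
\end{proof}

From now on we use the weights $w_k$ at all levels $k+j$. For a function
$\varphi(k,j)$, put $\mathbf E\,\varphi=\Mean_j\Mean_k\varphi(k,j)$.

Let $g_l\in\Lambda(\KK_l)$ be the generic point of $G_l$, where $l=k+j$. At a $k$-place
$F$ of $\KK_l$, represent $y_l$ by a primitive vector $\hat y$. This vector and its
derivatives in $d$ local coordinates span a sublattice of $g_l^*\mathcal S$, of some
colength $\delta_F\geq0$. Taking determinants and using \eqref{eq:K}, we get
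\begin{equation}\label{eq:Gauss}
h_k(g_l,\SO_{\GG}(1))+\sum\nolimits_Fw_k(F)\delta_F\leq r_k(\KK_l)+(d+1)q^{-l}.
\end{equation}
Both terms on the left are non-negative. By Proposition~\ref{prop:unram}, the formula
\[ \ell(B)=\mathbf E\,q^{k+j}h_k(g_{k+j},B) \]
therefore defines a movable functional on $\Lambda$. It induces one on $X$, which
satisfies $\ell(f^*\fa)=q\ell(\fa)$ by shift invariance in $j$. By
Corollary~\ref{cor:gcd},
\begin{equation}\label{eq:gcd2}
\ell(I_Z)=0\qquad\text{if }Z\subset X,\ \operatorname{codim}Z\geq2.
\end{equation}

\begin{proposition}\label{prop:trans}
Let $s$ be a form whose divisor on $X$ is reduced and has no postcritical component.
Then
\[ \mathbf E\;q^{k+j}\sum\nolimits_Fw_k(F)\,\bigl(\ord_F(y_{k+j}^*s)-1\bigr)^+=0, \]
where $F$ runs over the $k$-places of $\KK_{k+j}$ and $x^+=\max\{x,0\}$.
\end{proposition}

\begin{proof}
Put $s_i=s\circ\Phi^i$. Its divisor on $X$ is again reduced. Let $\ft_i$ be the ideal
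sheaf on $\Lambda$ defined by the restriction of $ds_i$ to $\mathcal S$. By Euler's
formula, $\ft_i$ contains the ideal of $s_i$.

\emph{Step}~1. We shall prove: \emph{Only finitely many prime divisors of $\Lambda$
lie in the zero set of some $\ft_i$.}

Let $\FF$ be the algebraic closure of $\CC(X)$ in $\CC(\Lambda)$, and $X'$ a smooth
projective model of $\FF$. A general point of $\Lambda$ gives a tangent $d$-plane of
$X'$. These planes span a non-zero saturated subsheaf $\mathcal D\subset T_{X'}$. The
functions in $\FF$ annihilated by $\mathcal D$ form a subfield of transcendence degree
less than $n$, which is stable under $\tilde f^*$. By (P1) they are constant.

By Jouanolou's argument \cite{Jo}, $\mathcal D$ is then tangent to only finitely many
prime divisors. We recall it. Otherwise the closed logarithmic $1$-forms with poles
along such divisors form an infinite-dimensional space. They restrict to elements of
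the finite-dimensional space $\operatorname{Hom}(\mathcal D,\SO_{X'})$, so an
infinite-dimensional subspace annihilates $\mathcal D$. In this subspace there is a
relation $\omega_0=\sum a_i\omega_i$, with the $\omega_i$ independent over $\FF$ and
some $a_i$ non-constant. Differentiating, we see that each $da_i$ is a combination of
the $\omega_i$. So $\mathcal D$ annihilates $a_i$, a contradiction.

Over a dense open subset of $X'$, the map $X'\to X$ is \'etale, the normalization of
$\Lambda$ is flat over $X'$ with irreducible fibers, and the planes in each fiber span
$\mathcal D$. A prime divisor in the zero set of $\ft_i$ that meets this open part is
the whole preimage of a component of the divisor of $s_i$. Since $s_i$ is reduced,
$\mathcal D$ is tangent to that component. This proves the assertion.

\emph{Step}~2. The restriction to $\CC(X)$ of a divisorial valuation $v$ of
$\CC(\Lambda)$ is trivial or divisorial. Since $v(\ft_i)\leq v(s_i)$,
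Lemma~\ref{lem:val} gives $\Mean_iq^{-i}v(\ft_i)=0$. The bundle
$\mathcal S\otimes\SO_\GG(1)$ is globally generated, so Lemma~\ref{lem:orth} applies
to the $\ft_i$ with $A=(\deg s)H+\SO_\GG(1)$. Thus $\inf_iq^{-i}\ell(\ft_i)=0$.

At each place, $\Phi$ takes a primitive vector for $y_{l+1}$ to one for $y_l$, and
$d\Phi$ maps the lattice $g_{l+1}^*\mathcal S$ into $g_l^*\mathcal S$. Hence
$h_k(g_{l+1},\ft_{i+1})\geq h_k(g_l,\ft_i)$, and $q^{-i}\ell(\ft_i)$ is non-decreasing.
So $\ell(\ft_0)=0$. The form $s_i$ satisfies the same hypotheses as $s$, and therefore
$\ell(\ft_i)=0$ for every $i$.

\emph{Step}~3. Suppose that $y_l^*s_i$ has order $\mu$ at $F$. Then $ds_i$ takes values
of order at least $\mu-1$ on $\hat y$ and its derivatives. Hence
$(\mu-1)^+\leq\ord_F(g_l^*\ft_i)+\delta_F$. The sum in the proposition can only
increase if we compute it over the $k$-places of $\KK_{k+j+i}$, where
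$y_{k+j}^*s=y_{k+j+i}^*s_i$. By \eqref{eq:Gauss} and Proposition~\ref{prop:unram}, the
quantity in the proposition is at most $q^{-i}(\ell(\ft_i)+d+1)=q^{-i}(d+1)$. Let
$i\to\infty$.
\end{proof}

We now compare two sheets of the tower. Let $H'$ be the sum of the two pullbacks of
$H$ to $X\times X$. It polarizes $f\times f$.

\begin{proposition}\label{prop:corr}
There are $\varepsilon>0$ and a backward chain $(W_r)$ for $f\times f$ such that $W_0$
is the diagonal, $W_1\neq W_0$, and $K+\varepsilon H'$ is not pseudo-effective on a
resolution of $W_r$ for any $r\geq1$.
\end{proposition}

\begin{proof}
There are finitely many candidates for each $W_r$. So it suffices to construct
$W_1,\dots,W_\rho$ for each $\rho$, with $\varepsilon$ independent of $\rho$.

\emph{Step}~1. \emph{Two facts on ramification}.
Let $R$ be a critical divisor as in (P3), and take $m$ from Lemma~\ref{lem:big}. There
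is an integer $c$ such that, for all $r\geq1$ and $a\geq r+c$:
\begin{enumerate}
\item[(i)] if $D$ is postcritical and $f^r$ is branched along $f^a(D)$, then $D\in\SP$;
\item[(ii)] $e_R(f^a)$ is at least twice the least common multiple of the ramification
indices of $f^r$ over $f^a(R)$.
\end{enumerate}
Indeed, if $R'$ and $R''$ are critical and $R'$ is not preperiodic, an equality
$f^i(R')=f^{i'}(R'')$ determines $i-i'$. This gives (i). It also gives (ii) when $R$ is
not preperiodic, the least common multiple being $1$. Suppose that $R$ is periodic, and
put $P=f^{a-r}(R)$. A non-periodic critical divisor occurs at most once in an orbit. So
every index of $f^r$ over $f^a(R)$ divides $c'e_P(f^r)$ for a fixed integer $c'$. As
$e_R(f^a)=e_R(f^{a-r})e_P(f^r)$ and $e_R(f^i)\to\infty$, we get (ii).

\emph{Step}~2. \emph{A functional on pairs}.
We have $[\KK_l:\KK_0]\geq q^{dl}/\deg V_0$ and $[\KK_{l+1}:\KK_l]\leq q^n$. So the set
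of $l$ with $\KK_{l+1}\neq\KK_l$ has positive mean. For such $l$, choose an embedding of
$\bigcup_i\KK_i$ into its algebraic closure which is the identity on $\KK_l$ but not on
$\KK_{l+1}$. Let $y'_{l+i}$ be the image of $y_{l+i}$.

Fix a large integer $b\geq\rho+c+m$. For all $l$ in some set $A$ of positive mean, the
point $(y_{l+b},y'_{l+b})$ lies on the same irreducible component $W_b$ of
$(f^b\times f^b)^{-1}(W_0)$, and $W_b$ dominates $W_0$. Put
$W_r=(f\times f)^{b-r}(W_b)$. Then $W_1\ne W_0$, because $y_{l+1}\neq y'_{l+1}$. Define a
movable functional on $W_b$ by
\[ \lambda(B)=\frac1{\Mean(A)}\,\mathbf E\Bigl[\mathbf 1_A(l)\,q^l\,
h_k\bigl((y_{l+b},y'_{l+b}),B\bigr)\Bigr],\qquad l=k+j. \]

Let $(x_b,x'_b)$ be the generic point of $W_b$, and put $x_i=f^{b-i}(x_b)$ and
$x'_i=f^{b-i}(x'_b)$. Let $W_{i,i'}$ be the normalization of $X$ in $\CC(x_i,x'_{i'})$,
with respect to $x_0$. Then $W_{r,r}$ is the normalization of $W_r$, each $x_i$ is a
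finite morphism to $X$, and $\lambda(x_i^*H)=q^{-i}$. By \eqref{eq:gcd2}, $\lambda$
vanishes on the ideals of $W_{i,i'}$ with zero set of codimension at least two. So it
takes the same value on two ideals that agree in codimension one. Hence
$\lambda(D):=\lambda(I_D)$ extends $\lambda$ to Weil divisors, compatibly with linear
equivalence and with pullback by these finite morphisms.

\emph{Step}~3. We shall prove: \emph{If $1\leq r\leq\rho$ and $W=W_{b,r}$, then
$\lambda(K_W)\leq Cq^{-b}$, where $C$ depends only on $X$, $H$ and $f$.}

Let $D'$ be a prime divisor along which $x_b\colon W\to X$ is ramified, and put
$D=x_b(D')$. Then $f^r$ is branched along $f^b(D)$. By (i), either $D\in\SP$ or $D$ is
not postcritical. We claim that $\lambda(D')=0$ in the second case.

A very general form $s$ of large degree vanishing on $D$ satisfies the hypotheses of
Proposition~\ref{prop:trans}. Let $Z$ be the singular locus of $W$. For some $t$ we have
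$(x_b^*s)\,I_Z^t\subset I_{D'}^2$. For almost all $l\in A$, the pair $(y_{l+b},y'_{l+r})$
defines a point of $W$ over the compositum $\KK'=\KK_{l+b}(y'_{l+r})$. Let $F'$ be a
$k$-place of $\KK'$, with ramification index $e$ over the place $F$ of $\KK_{l+b}$, and
put $\mu=\ord_F(y_{l+b}^*s)$. Then $2\ord_{F'}(I_{D'})\leq e\mu+t\ord_{F'}(I_Z)$. Since
orders are integers,
\[ \ord_{F'}(I_{D'})\leq e(\mu-1)^++(e-1)+t\ord_{F'}(I_Z). \]
Multiply by $q^lw_k(F')$, sum over $F'$, and take means. The first term gives zero by
Proposition~\ref{prop:trans}, and the third gives zero by \emph{Step}~2. The weight of
the ramification divisor of $\KK'/\KK_{l+b}$ is at most $r_k(\KK_{l+r})$, because $\KK'$
is the compositum of $\KK_{l+b}$ with a conjugate of $\KK_{l+r}$ over $\KK_k$. So the
second term gives zero by Proposition~\ref{prop:unram}. This proves the claim.

By the ramification formula,
$\lambda(K_W)\leq\lambda\bigl(x_b^*(K_X+\sum_{P\in\SP}P)\bigr)\leq Cq^{-b}$.

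\emph{Step}~4. \emph{End of the proof}.
Let $r+c\leq a\leq b$, and let $D'$ be a prime divisor of $W=W_{b,r}$ with $x_a(D')=R$.
Then $e_{D'}(x_0)=e_{D'}(x_a)\,e_R(f^a)$. By Abhyankar's lemma, the ramification indices
of $x_0\colon W_{r,r}\to X$ over $f^a(R)$ divide the least common multiple in (ii). So
$W\to W_{r,r}$ has index at least $2e_{D'}(x_a)$ along $D'$. Therefore its ramification
divisor $\mathcal R$ satisfies $\mathcal R\geq x_a^*R$.

Pulling back Lemma~\ref{lem:big} by $x_{r+c+m}$, we get
$m\sum_{a=r+c}^{r+c+m}\lambda(x_a^*R)\geq q^{-r-c-m}$. Hence
$\lambda(\mathcal R)\geq6\varepsilon q^{-r}$, where $6\varepsilon=q^{-c-m}/(m(m+1))$. If
$b$ was chosen with $Cq^{-b}\leq\varepsilon q^{-\rho}$, then \emph{Step}~3 gives
\[ \lambda(K_{W_{r,r}})=\lambda(K_W)-\lambda(\mathcal R)\leq-5\varepsilon q^{-r}. \]
Since $\lambda(H')=2q^{-r}$ on $W_{r,r}$, no multiple of $K_{W_{r,r}}+2\varepsilon H'$ is
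linearly equivalent to an effective divisor. As $H'$ is big, $K+\varepsilon H'$ is not
pseudo-effective on a resolution.
\end{proof}

\section{The proof of Theorems~\ref{ThA} and \ref{ThB}}

\begin{proof}[Proof of Theorem~\ref{ThA}]
If $V_k$ is of general type, then so is $V_{k+1}$. So we may suppose that no $V_k$ is of
general type, and seek a contradiction. Let $(W_r)$ be the chain of
Proposition~\ref{prop:corr}. Its members are distinct, and each is finite and surjective
over both factors of $X\times X$. Apply Lemma~\ref{lem:curves} to it, obtaining a family
$\SY$ of $e$-dimensional subvarieties of $X\times X$ with $1\leq e\leq n$. Replacing $f$
by an iterate, we may assume that $\SY$ is invariant under $f\times f$.

If $e<n$, the images of the general members of $\SY$ in the first factor form an invariant
covering family of $e$-dimensional subvarieties of $X$. This contradicts (P1) by
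Lemma~\ref{lem:family}.

So $e=n$, and infinitely many $W_r$ are members of $\SY$. The union $X''$ of the members of
$\SY$ is an invariant subvariety of dimension $n+s$ with $s\geq1$. If $s<n$, the components
of the general fibers of the first projection $X''\to X$, viewed in the second factor, form
an invariant covering family of $s$-dimensional subvarieties. This again contradicts (P1).
Hence $X''=X\times X$.

Let $U\to Y$ be the family given by Lemma~\ref{lem:family}, and let $h$ and $g$ be the
induced endomorphisms of $U$ and $Y$. We have three equivariant, surjective and generically
finite morphisms
\[ p_0\colon U\to X\times X,\qquad p_1\colon U\to X\times Y,\qquad p_2\colon U\to X\times Y, \]
where $p_i$ uses the $i$-th factor of $X\times X$ for $i=1,2$.

There are a non-periodic prime divisor $D\subset X$ and an integer $i$ such that $e_D(f^i)$
exceeds every ramification index of $p_1$ over $f^i(D)\times Y$. Indeed, let $R$ be as in
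(P3). If $R$ is not preperiodic, take $D=R$ and $i$ so large that $p_1$ is not branched along
$f^i(R)\times Y$. If $R$ is periodic, take a non-periodic iterated preimage $D$ of $R$; then
$e_D(f^i)\to\infty$. It follows that $h^i$ is ramified along a prime divisor of $U$ that maps
onto $D\times Y$.

This divisor is not periodic, so it has infinitely many iterated preimages under $h$. Choose
one of them, $E$, which is not contracted by $p_0$ or $p_2$, and along which $p_2$ is
unramified. Some iterate of $h$ is ramified along $E$, so the same iterate of $f\times g$ is
ramified along $p_2(E)$. On the other hand, $p_1(E)=D_1\times Y$ for a prime divisor $D_1$, and
hence $p_0(E)=D_1\times X$. So $p_2(E)$ dominates both $X$ and $Y$. This is impossible, since
each ramification divisor of a product map is pulled back from one factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThB}]
The Zariski closures of the sets $Z\cap f^k(X(K))$ decrease, so they are equal to one closed set
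$Z_\infty$ for large $k$. Let $V$ be an irreducible component of $Z_\infty$. For every $k$, the
set $V\cap f^k(X(K))$ is dense in $V$. So some component of $f^{-k}(V)$ maps onto $V$ and has
a dense set of $K$-points. There are finitely many components for each $k$, and this property
passes to images. Hence there is a backward chain $(V_k)$ with $V_0=V$ in which every $V_k$ has
dense $K$-points. In particular every $V_k$ is defined over $K$.

If $\dim V>0$, then no $V_k$ is of general type, by the Bombieri--Lang conjecture. By
Theorem~\ref{ThA}, $V$ lies in a proper periodic subvariety. If $V$ is a point, then the $V_k$
are $K$-points of bounded canonical height. Two of them coincide by Northcott's theorem, so $V$
is periodic. This proves (1). A Zariski dense orbit meets no proper periodic subvariety, so (2)
follows.
\end{proof}

Corollary~\ref{CorC} uses the following criterion.

\begin{lemma}\label{lem:Pn}
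Let $f$ be a polarized endomorphism of $\PP^n$, $n\geq2$, with no totally invariant subvariety
and no preperiodic critical divisor. Then $f$ satisfies \textup{(P1)--(P3)}.
\end{lemma}

\begin{proof}
Only (P1) needs proof. Put $X=\PP^n$, and suppose that $\FF$, $\phi$ and $\EE$ violate (P1). We
may assume that $a=1$. The fields $\CC(X)\cdot\phi^k(\FF)$ decrease and so stabilize. Replacing
$\FF$ by the stable field and $\EE$ by $\phi^k(\EE)$, we may assume that
$\FF=\CC(X)\cdot\phi(\FF)$. Comparing degrees, we see that the normalization $X'\to X$ of $X$ in
$\FF$ is isomorphic to its own normalized pullback by $f$. So its branch divisor $B$ satisfies
$f(B)\subset B$. The components of $B$ are therefore preperiodic, hence not postcritical. Thus $f$
is unramified over their generic points, and $f^{-1}(B)\subset B$.

A non-empty proper closed set containing its preimage contains a totally invariant subvariety.
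So $B$ is empty, and $X'=X$ because $\PP^n$ is simply connected.

Replace $\EE$ by its algebraic closure in $\CC(X)$. The general fibers of the corresponding
rational map form an invariant covering family. The morphism $U\to X$ of Lemma~\ref{lem:family} is
then birational, and so has connected fibers. The endomorphism of $U$ is finite and open. So it
maps the fiber over $x$ onto the fiber over $f(x)$, for every $x$. Hence the set of points with
positive-dimensional fiber contains its preimage, and is empty. Thus $U=\PP^n$, and $\PP^n$ has a
non-constant morphism to a variety of smaller dimension. This is absurd.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorC}]
A general $f$ has no totally invariant subvariety \cite{DS}, and it is not postcritically finite
\cite{GTV}. As the defining forms vary, their Jacobian matrix at a fixed point runs through all
square matrices. Since the variety of singular matrices is normal, the ramification divisor of a
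general $f$ is normal. Being ample it is connected, hence irreducible. So it is not preperiodic,
and Lemma~\ref{lem:Pn} applies.
\end{proof}

\end{document}
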